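\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand\dd{{\mathrm d}}
\newcommand\vep{\varepsilon}
\newcommand\vph{\varphi}
\newcommand\sm{\sigma}
\newcommand\dt{\delta}
\newcommand\gm{\gamma}
\newcommand\ld{\lambda}
\newcommand\Sm{\Sigma}
\newcommand\Gm{\Gamma}
\newcommand\CA{\mathcal{A}}
\newcommand\CE{\mathcal{E}}
\newcommand\CJ{\mathcal{J}}
\newcommand\CO{\mathcal{O}}
\newcommand\CR{\mathcal{R}}
\newcommand\BC{\mathbb{C}}
\newcommand\BP{\mathbb{P}}
\newcommand\BQ{\mathbb{Q}}
\newcommand\BR{\mathbb{R}}
\newcommand\BZ{\mathbb{Z}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
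\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Topological types of stable minimal surfaces]{Topological types of stable minimal surfaces\\ in hyper-K\"ahler four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper determines the topological types of stable minimal surfaces in hyper-K\"ahler $4$-manifolds. Unless stated otherwise, a surface is closed, connected, oriented and immersed. Each of its tangent planes is a complex line for exactly one parallel complex structure, and this defines a Gauss map to $S^2$. A minimal surface has \emph{type} $(\gm,d)$ if its genus is $\gm$ and its Gauss map has degree $d$. Its normal Euler number is then $2\gm-2-2d$. One has $d\geq0$, with equality precisely for holomorphic curves.

The basic example with $d>0$ is the sphere of type $(0,1)$ in the Atiyah--Hitchin manifold. It is strictly stable \cite{MW1}, and Tsai and Wang \cite{TW} proved that it is calibrated and is the only compact minimal surface there. Foscolo \cite{Fo} transplanted it to K3 surfaces, where Micallef and Wolfson \cite{MW2} had found non-holomorphic area minimizers of undetermined topology. Two restrictions are known when $d>0$. Stability implies $2d\geq\gm+2$ \cite{MW1}, and strict stability implies $d\geq\gm+1$ by a theorem of Donaldson \cite[Proposition 26]{Do}. To our knowledge, $(0,1)$ is the only type with $d>0$ for which a strictly stable example has been available.

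\begin{thma}
Let $\gm$ and $d$ be non-negative integers.
\begin{enumerate}
\item A stable minimal surface of type $(\gm,d)$ exists in some hyper-K\"ahler $4$-manifold if and only if $d=0$, or $d\geq\gm+1$, or $(\gm,d)=(2,2)$.
\item A strictly stable one exists if and only if $(\gm,d)=(0,0)$ or $d\geq\gm+1$.
\end{enumerate}
The type $(2,2)$ is realized in a flat torus, and all the others in K3 surfaces.
\end{thma}

Yau \cite[Problem 64]{Ya} asked for a classification of the stable minimal spheres in simply-connected Ricci-flat K\"ahler manifolds. In dimension four, Foscolo and Trinca \cite{FT} recast this as the question of whether such spheres are characterized by $d\leq1$, and they found unstable spheres with $d=1$. The other implication also fails, for every $d\geq2$ and in a single metric.

\begin{thmb}
For any integer $N\geq1$, there is a non-empty open set of hyper-K\"ahler metrics on the K3 surface, each of which admits all of the following:
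\begin{enumerate}
\item a strictly stable minimal surface of every type with $d\geq\gm+1+2\lfloor\gm/N\rfloor$, and in particular a strictly stable minimal sphere of every degree $d\geq1$;
\item infinitely many strictly stable minimal spheres which are null-homotopic;
\item embedded strictly stable minimal spheres of self-intersection $-4,-6,\ldots,-16$.
\end{enumerate}
\end{thmb}

The obstruction in Theorem A comes from the equality case of the averaging argument in \cite{Mi} and \cite[\S5]{MW2}. For existence, we join flat tori in $T^4/\{\pm1\}$ by necks according to a graph, and then resolve the orbifold. A neck at an orbifold point was already used as a competitor in \cite{MW2}. We build the necks by Traizet's method of opening nodes \cite{Tr1,Tr2}, and we study their stability through the energy, as in \cite{EM}. The terms that could destroy stability are multiples of values of the Weierstrass $\wp$-function, and the necks are placed so that these values are zero.

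\section{Minimal surfaces in hyper-K\"ahler four-manifolds}

\subsection{The Gauss map}

Let $M$ be a hyper-K\"ahler $4$-manifold, oriented by its complex structures. Let $\Sm$ be a minimal surface in $M$, with normal bundle $\nu$ and Gauss map $a:\Sm\to S^2$. Both $T\Sm$ and $\nu$ are Hermitian line bundles with unitary connections.

We recall some standard facts; see \cite{We,ES}. The orthogonal complement of $a$ in the flat bundle $\Lambda^2_+$ is $a^*TS^2$, and it is also the real bundle underlying $T\Sm\otimes\nu$. For a suitable identification $S^2=\BC\BP^1$, the map $a$ is holomorphic and $T\Sm\otimes\nu\cong a^*T^*\BC\BP^1$. Thus
\begin{align}
\nu\cong T^*\Sm\otimes A^{-2}~,\qquad\text{where } A=a^*\CO(1)~, \label{normal}
\end{align}
as Hermitian line bundles with connection. In particular, $\deg\nu=2\gm-2-2d$.

Denote the curvature functions of $T\Sm$, $\nu$ and $A$ by $K$, $K^\perp$ and $\rho/2$. Then $K+K^\perp=-\rho$. The function $\rho$ is the Jacobian of $a$, so it is positive outside a finite set when $d>0$.

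\subsection{The second variation}

The second variation of area along a normal field $s$ is
\begin{align*}
Q(s)=\int_\Sm\langle\CJ s,s\rangle~,\qquad \CJ=\nabla^*\nabla+\CR-\CA~.
\end{align*}
Here $\CR$ is the ambient curvature term and $\CA$ is quadratic in the second fundamental form, as in \cite[\S3.1]{TW}. The surface is \emph{stable} if $Q\geq0$, and \emph{strictly stable} if $Q$ is positive definite. Since $M$ is Ricci-flat, $\tr\CR$ is twice the sectional curvature of the tangent plane. The Gauss equation then gives
\begin{align}
\tr(\CR-\CA)=2K~. \label{trace}
\end{align}

Split a connection into types, $\nabla=\nabla'+\nabla''$. On a Hermitian line bundle with curvature function $\kappa$,
\begin{align}
(\nabla')^*\nabla'-(\nabla'')^*\nabla''=\kappa~. \label{bochner}
\end{align}
It follows from \eqref{trace} and \eqref{bochner} that
\begin{align}
Q_0(s):=\frac{Q(s)+Q(is)}{2}=\int_\Sm|\nabla s|^2+K|s|^2=\int_\Sm 2|\nabla''s|^2-\rho|s|^2~. \label{average}
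\end{align}
For a holomorphic curve no averaging is needed: $\nu\cong T^*\Sm$, and the classical formula $Q(s)=2\int|\nabla''s|^2$ holds. It also holds for compactly supported fields on a non-compact curve.

\subsection{The obstruction}

\begin{prop}\label{obstruction}
Let $\Sm$ be a stable minimal surface of type $(\gm,d)$ with $d>0$. Then either $d\geq\gm+1$, or $(\gm,d)=(2,2)$ and $\Sm$ is not strictly stable.
\end{prop}

\begin{proof}
If $T^*\Sm\otimes A^{-1}$ has no non-zero holomorphic section, the Riemann--Roch theorem gives $d+1-\gm=h^0(A)\geq2$. Suppose instead that $\beta\neq0$ is such a section.

Regard $A^{-1}$ as a subbundle of $\Sm\times\BC^2$, and let $\psi_1,\psi_2$ be the orthogonal projections of the standard basis onto it. They satisfy $\nabla'\psi_j=0$ and $|\psi_1|^2+|\psi_2|^2=1$. By \eqref{bochner}, and by taking the Laplacian of the last identity,
\begin{align}
2(\nabla'')^*\nabla''\psi_j=\rho\,\psi_j\qquad\text{and}\qquad 2\sum_j|\nabla''\psi_j|^2=\rho~. \label{psi}
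\end{align}
By \eqref{normal}, $s_j=\beta\otimes\psi_j$ is a normal field. Equations \eqref{average} and \eqref{psi} give $Q_0(s_1)+Q_0(s_2)=0$. Hence $\Sm$ is not strictly stable; this much is Donaldson's theorem.

Since $Q_0\geq0$, both $s_j$ lie in the kernel of $Q_0$. That is, $2(\nabla'')^*\nabla''s_j=\rho\,s_j$. In a holomorphic coordinate $w$, the operator $(\nabla'')^*\nabla''$ is a multiple of $\nabla_w\nabla_{\bar w}$. Subtracting $\beta$ times the first equation of \eqref{psi} leaves
\begin{align*}
\nabla_w\beta\otimes\nabla_{\bar w}\psi_j=0\qquad\text{for } j=1,2~.
\end{align*}
As $\rho>0$ on a dense set, $\beta$ is parallel. Therefore $A\cong T^*\Sm$ and $d=2\gm-2$. Since $d>0$, we have $\gm\geq2$, and $2\gm-2\geq\gm+1$ unless $\gm=2$.
\end{proof}

\section{Minimal surfaces in the flat orbifold}

\subsection{Diagrams}

Let $E=\BC/(\BZ+i\BZ)$, let $E_2$ be its group of four half-periods, and put $\eta=\frac{1+i}{2}\in E_2$. The fixed points of $-1$ on $T^4=E\times E$ form the set $E_2\times E_2$. The Weierstrass function of the square lattice satisfies
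\begin{align}
\wp(w)=w^{-2}+O(w^2)~,\qquad \wp(\eta)=0~,\qquad -\int_{w_0}^{w_0+\omega}\wp\,\dd w=\pi\bar\omega\quad\text{for }\omega=1,i~. \label{wp}
\end{align}

Consider a finite, connected, simple graph $\Gm$ with at least one edge. Suppose that each vertex $v$ has a \emph{color} $k(v)\in\BZ/4$ and a \emph{label} $\ell(v)\in E_2$, and that the colors of adjacent vertices differ by $\pm1$. An edge is \emph{positive} if its colors are $\{0,1\}$ or $\{2,3\}$, and \emph{negative} otherwise. A \emph{cluster} is a connected component of the union of the positive edges, or of the union of the negative edges. Each cluster involves two colors.

\begin{defn}\label{diagram}
We call $\Gm$ a \emph{diagram} if the following conditions hold.
\begin{enumerate}
\item[(a)] The neighbors of any vertex have distinct labels. If two of them have different colors, their labels differ by $\eta$.
\item[(b)] Every cluster is a tree. Let $p,p'$ be the numbers of its vertices of the two colors. Delete any one of its edges, and let $p_1,p_1'$ be the corresponding numbers for either remaining piece. Then $p_1p'\neq p_1'p$.
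\end{enumerate}
The \emph{type} of $\Gm$ is $(\gm,d)$, where $\gm=b_1(\Gm)$ and $d$ is the number of negative edges. We say that $\Gm$ is \emph{$L$-bounded} if each cluster has at most $L$ vertices, and each ball of radius $R\geq1$ in $\Gm$ has at most $LR$ vertices.
\end{defn}

The inequality in (b) is automatic when $p$ and $p'$ are coprime. Note that $L$ does not bound the size of $\Gm$. All the estimates below are uniform over $L$-bounded diagrams, which is why one metric will serve for infinitely many of them.

According as $k(v)=0,1,2,3$, define $f_v:E\to T^4$ by
\begin{align*}
f_v(w)=(w,\ell(v))~,\quad(\ell(v),w)~,\quad(\bar w,\ell(v))~,\quad(\ell(v),\bar w)~.
\end{align*}
For an edge $vv'$, we have $f_v(\ell(v'))=f_{v'}(\ell(v))$. Moreover, $\dd f_v=\re(y_v\,\dd w)$, where $y_v=y_{k(v)}$ and
\begin{align*}
y_0=(1,-i,0,0)~,\qquad y_1=(0,0,1,-i)~,\qquad y_2=\bar y_0~,\qquad y_3=\bar y_1~.
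\end{align*}
For the standard bilinear product on $\BC^4$, $y_k\cdot y_l=2$ if $l=k+2$, and $y_k\cdot y_l=0$ otherwise.

\subsection{Opening the nodes}

Fix a diagram, and let $\sm=(\sm_v)$ and $t=(t_e)$ be small complex parameters indexed by its vertices and edges. They are measured in the supremum norm. Put
\begin{align*}
\tau_v=i(1-2\pi\sm_v)\qquad\text{and}\qquad E_v=\BC/(\BZ+\tau_v\BZ)~.
\end{align*}
We transfer $f_v$ and the half-periods to $E_v$ by the real linear map $1\mapsto1$, $i\mapsto\tau_v$.

For an edge $e=vv'$, use the coordinates $z=w-\ell(v')$ on $E_v$ and $z'=w-\ell(v)$ on $E_{v'}$. Remove the discs $|z|\leq10|t_e|$ and $|z'|\leq10|t_e|$, and identify what remains of $|z|<\frac1{10}$ and $|z'|<\frac1{10}$ by
\begin{align*}
zz'=t_e~.
\end{align*}
We call this annulus the \emph{neck} of $e$. When all $t_e\neq0$, the result is a closed Riemann surface $S$. The maps $w\mapsto-w$ define an involution $\iota$ of $S$, whose fixed points are the unused half-periods. The quotient $S/\iota$ consists of spheres joined by tubes along $\Gm$, and thus has genus $b_1(\Gm)$.

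\begin{lem}\label{harmonic}
There is a harmonic map $F:S\to T^4$ with $F\circ\iota=-F$, such that $\dd F=\re(\vph_v\,\dd w)$ on $E_v$ with $\vph_v$ holomorphic, and
\begin{align}
F=f_v(\ell(v'))+\re\big(u_{vv'}(z)+u_{v'v}(z')\big) \label{neck}
\end{align}
on the neck of $vv'$. Here $u_{vv'}(z)=\sum_{n\ \mathrm{odd}}x_{vv',n}z^n$ is bounded and holomorphic on $|z|<\frac1{10}$.

These functions depend smoothly on $(\sm,t)$ in a full neighborhood of the origin. The neighborhood and the bounds on derivatives do not depend on $\Gm$. To first order in $(\sm,t)$,
\begin{align}
\begin{split}
\vph_v&=y_v+\pi\sm_vy_v-\pi\bar Y_v-\sum_{v'\sim v}t_{vv'}\,\wp(w-\ell(v'))\,y_{v'}~,\\
Y_v&=\sm_vy_v+\sum_{v'\sim v}t_{vv'}\,y_{v'}~,
\end{split}\label{first}
\end{align}
and $\dd u_{vv'}/\dd z$ is given by the same formula with the pole at $z=0$ removed.
\end{lem}

\begin{proof}
Consider the Banach space of collections $u=(u_{vv'})$ of bounded, odd, holomorphic, $\BC^4$-valued functions on $|z|<\frac1{10}$, with the supremum norm. Given $u$, set
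\begin{align*}
\vph_v=c_v-\sum_{v'\sim v}\ \sum_{n\ \mathrm{odd}}\frac{t_{vv'}^n}{(n-1)!}\,\wp_v^{(n-1)}(w-\ell(v'))\,x_{v'v,n}~,
\end{align*}
where $\wp_v$ is the Weierstrass function of $E_v$. The form $\vph_v\dd w$ has no periods around the removed discs. Hence there is a unique $c_v\in\BC^4$ for which $\re(\vph_v\dd w)-\dd f_v$ is exact. The difference $\vph_v\dd w-\dd[u_{v'v}(t_{vv'}/z)]$ extends holomorphically over $|z|<\frac1{10}$. Let $\hat u_{vv'}$ be its odd primitive.

The map $u\mapsto\hat u$ is real affine. By Cauchy's estimate $|x_{vv',n}|\leq10^n\|u\|$, it depends smoothly on $(\sm,t)$, and its linear part has norm $O(\|t\|)$. The bounds are independent of $\Gm$, because $\hat u_{vv'}$ involves only $v$ and at most four edges. So there is a unique fixed point, and it depends smoothly on $(\sm,t)$ with uniform bounds.

For this $u$, define $F$ on $E_v$ as $f_v$ plus the odd primitive of $\re(\vph_v\dd w)-\dd f_v$. On a neck, the definitions from both sides equal \eqref{neck}.

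At the origin, $u_{vv'}=y_vz$. Thus only the terms with $n=1$ contribute to first order. By the last formula of \eqref{wp}, the real periods of \eqref{first} along $1$ and $\tau_v$ are $\re y_v$ and $\re(iy_v)$ to first order. This identifies $c_v$.
\end{proof}

A tangent vector $\ld=(\dot\sm,\dot t)$ of the parameter space is represented by an $\iota$-invariant Beltrami differential $\mu_\ld$, as follows.
\begin{itemize}
\item On $E_v$, use the deformation $w\mapsto w+\dot\tau_v\,\chi(\im w)$. Here $\chi$ is odd, increases by $1$ over a period, and is locally constant away from $\pm\frac14\im\tau_v$. This gives $\mu_\ld=\pi\dot\sm_v\chi'$.
\item On a neck, put $\zeta=\log z$ and use $\zeta\mapsto\zeta+(\dot t_e/t_e)\,\chi(\re\zeta)$. Here $\chi=0$ near $|z|=\frac1{10}$ and $\chi=1$ near $|z'|=\frac1{10}$. This gives $\mu_\ld=\dot t_e\chi'/(2t_e)$.
\end{itemize}
These contributions have disjoint supports.

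\begin{lem}\label{coordinates}
Suppose that $(\sm,t)$ is smaller than an absolute constant, and that all $t_e\neq0$. An $\iota$-invariant holomorphic quadratic differential $\Phi$ with $\int_S\mu_\ld\Phi=0$ for all $\ld$ must vanish. Every $\iota$-invariant Beltrami differential has the form $\mu_\ld+\bar\partial W$, where $W$ is an $\iota$-invariant vector field.
\end{lem}

\begin{proof}
On a neck, $\Phi/(\dd z/z)^2$ is an even Laurent series. By hypothesis it has no constant term. Hence $\Phi=b_{vv'}(z)\,\dd z^2+b_{v'v}(z')\,\dd z'^2$, where the $b$'s are even holomorphic functions on the disc of radius $\frac1{10}$. Let $B$ be the largest of their suprema.

On $E_v$, the function $\Phi/\dd w^2$ has the singular parts $t_e^2z^{-4}b_{v'v}(t_e/z)$. It is therefore a constant plus a series in derivatives of $\wp_v$. This series is $O(\|t\|^2B)$ outside the necks, and so are its regular parts inside them. The constant has the same bound, since by hypothesis $\Phi/\dd w^2$ has zero mean on the circle $\im w=\frac14\im\tau_v$. Thus $B\leq C\|t\|^2B$. It follows that $B=0$ and $\Phi=0$.

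Let $\Gm$ have $n_0$ vertices and $n_1$ edges. Invariant holomorphic quadratic differentials correspond to quadratic differentials on $S/\iota$ with at most simple poles at the $4n_0-2n_1$ branch points. They form a space of dimension $3(n_1-n_0)+4n_0-2n_1=n_0+n_1$, which is the number of parameters. The second assertion now follows from Serre duality.
\end{proof}

\subsection{Critical points of the energy}

For small $\vep>0$, equip $T^4$ with the flat metric
\begin{align*}
G=\dd x_1^2+\dd x_2^2+\dd x_3^2+\dd x_4^2+4\pi\vep\,\dd x_1\dd x_3~,
\end{align*}
extended bilinearly to $\BC^4$. Then $G(y_k,y_k)=0$ and $G(y_k,y_{k\pm1})=2\pi\vep$. The map $F$ is harmonic for any flat metric. Let $\CE(\sm,t)=\frac12\int_S|\dd F|^2_G$ be its energy.

\begin{prop}\label{critical}
Given $L$, the following holds for all sufficiently small $\vep>0$ and all $L$-bounded diagrams. The function $\CE$ has a critical point with
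\begin{align*}
\|(\sm,t)\|\leq C\vep~,\qquad |t_e|\geq\frac{\vep}{2L}\ \text{ for all } e~,\qquad \Hess\CE(\ld,\ld)\geq c\,|\ld|^2~.
\end{align*}
Here $|\ld|$ is the Euclidean norm, and $c,C>0$ depend only on $L$. At this point, $F$ is conformal.
\end{prop}

\begin{proof}
Let $\Phi=G(\vph_v,\vph_v)\,\dd w^2$. When $\dd w$ is deformed to $\dd w+\mu\,\dd\bar w$, the first variation of the energy is $-\re\int\mu\Phi$, integrated against the Lebesgue measure of the coordinate. By \eqref{neck}, the constant term of $\Phi/\dd\zeta^2$ on the neck of $e=vv'$ is $-2t_eP_e$, where
\begin{align*}
P_e=\sum_{n\ \mathrm{odd}}n^2\,t_e^{n-1}\,G(x_{vv',n},x_{v'v,n})~.
\end{align*}
Let $P_v$ be the mean of $G(\vph_v,\vph_v)$ on the circle $\im w=\frac14\im\tau_v$. Inserting $\mu_\ld$ gives
\begin{align}
\dd\CE=-\pi\re\Big(\sum_vP_v\,\dd\sm_v+2\sum_eP_e\,\dd t_e\Big)~. \label{gradient}
\end{align}
By Lemma \ref{harmonic}, the coefficients are smooth in a full neighborhood of $(\sm,t,\vep)=0$, with uniform bounds in the supremum norm.

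Write $O_2$ for terms that vanish to second order in $(\sm,t,\vep)$. By \eqref{wp} and \eqref{first},
\begin{align*}
x_{vv',1}=y_v+\pi\sm_vy_v-\pi\bar Y_v-\sum_{v''\sim v,\ v''\neq v'}t_{vv''}\,\wp\big(\ell(v')-\ell(v'')\big)\,y_{v''}+O_2~.
\end{align*}
\emph{Each term of the last sum has zero product with $y_{v'}$.} Indeed, if $v'$ and $v''$ have the same color, then $y_{v'}\cdot y_{v''}=0$. If they do not, the coefficient is $\wp(\eta)=0$ by Definition \ref{diagram}(a). Consequently,
\begin{align*}
P_v=-2\pi\,y_v\cdot\bar Y_v+O_2~,\qquad P_e=2\pi\vep-\pi\big(y_{v'}\cdot\bar Y_v+y_v\cdot\bar Y_{v'}\big)+O_2~.
\end{align*}
Up to $O_2$, the form \eqref{gradient} is thus the differential of
\begin{align*}
\CE_0&=\pi^2\sum_v|Y_v|^2-4\pi^2\vep\sum_e\re t_e\\
&=2\pi^2\sum_v\big(|\sm_v|^2+|t_v^+|^2+|t_v^-|^2\big)-4\pi^2\vep\sum_e\re t_e~,
\end{align*}
where $t_v^+$ and $t_v^-$ are the sums of $t_e$ over the positive and the negative edges at $v$.

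The Hessian of $\CE_0$ is block diagonal, with one block for each $\sm_v$ and one for each cluster. A cluster is a tree, so by removing leaves one at a time we see that its block is positive definite. Only finitely many blocks occur for a given $L$.

The critical point of $\CE_0$ has $\sm=0$, and $t_v^\pm+t_{v'}^\pm=\vep$ for each edge $vv'$ of sign $\pm$. On a cluster, $t_v^\pm$ therefore takes one value $T$ on the first color, and the value $T'=\vep-T$ on the second. Summing $t_e$ over the cluster gives $pT=p'T'$. Delete an edge $e$, and sum with alternating signs over one piece. This gives
\begin{align*}
\pm t_e=p_1T-p_1'T'=\frac{p_1p'-p_1'p}{p+p'}\,\vep~.
\end{align*}
By Definition \ref{diagram}(b), $|t_e|\geq\vep/L$.

The implicit function theorem in the supremum norm yields a zero of \eqref{gradient} within $O(\vep^2)$ of this point. There, $\Hess\CE-\Hess\CE_0$ is a symmetric matrix whose rows have $\ell^1$-norm $O(\vep)$. Its Euclidean operator norm is then $O(\vep)$ as well. Finally, $\Phi=0$ by Lemma \ref{coordinates}.
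\end{proof}

From now on, $F$ denotes the map at this critical point.

\begin{lem}\label{shape}
For small $\vep$, the map $F$ is a minimal immersion, and $F^{-1}(E_2\times E_2)$ is the fixed point set of $\iota$. The Gauss map descends to $S/\iota$, where its degree is the number of negative edges.
\end{lem}

\begin{proof}
Outside the discs $|z|<\frac1{20}$, we have $F=f_v+O(\vep)$ with all derivatives, and $F=f_v$ at the fixed points of $\iota$. On the bidisc $|z|,|z'|\leq\frac1{20}$, the right-hand side of \eqref{neck} is $O(\vep)$-close in $C^1$ to the affine embedding with linear part $\re(y_vz+y_{v'}z')$. Hence it is an embedding, and it sends only the origin to $E_2\times E_2$. Since $t_e\neq0$, the first two assertions follow.

Oriented planes correspond to null lines $[\vph]$, which form a quadric $\BC\BP^1\times\BC\BP^1$. The Gauss map is the projection of $[\vph]$ to one factor, and is $\iota$-invariant. For $\vep=0$, this projection is constant on the lines $\overline{y_0y_1}$ and $\overline{y_2y_3}$. Its values there are $J_0$ and $-J_0$, where $J_0$ is the complex structure of $E\times E$. It has degree one on the lines $\overline{y_1y_2}$ and $\overline{y_3y_0}$ of the other ruling.

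Now $[\vph]$ is $O(\vep)$-close to $[y_v]$ outside the necks, and to $[y_vz^2-t_ey_{v'}]$ on the neck of $e=vv'$. Thus a negative edge contributes $2$ to the degree on $S$, and a positive edge contributes $0$.
\end{proof}

\subsection{Equivariant stability}

Fix $L$ and a small $\vep$. In what follows, constants may depend on $L$ and $\vep$, but not on $\Gm$. Let $r$ be the distance to $E_2\times E_2$.

The circles $|z|=|t_e|^{1/2}$ cut $S$ into connected $\iota$-invariant pieces $S_v$. Since $|t_e|$ is bounded below, the proof of Lemma \ref{shape} shows that these pieces are uniformly bi-Lipschitz to finitely many models. It also shows that the second fundamental form and its derivatives are uniformly bounded, and that $r$ is uniformly bounded below away from the fixed points of $\iota$.

We call $\xi:S\to\BR^4$ \emph{odd} if $\xi\circ\iota=-\xi$. The odd fields are the variations that descend to $T^4/\{\pm1\}$.

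\begin{prop}\label{flatstable}
There is $c>0$ such that every odd normal field $s$ along $F$ satisfies
\begin{align*}
Q(s)\geq c\int_S|\nabla s|^2+r^{-2}|s|^2~.
\end{align*}
\end{prop}

\begin{proof}
Regard the energy as a function of both the map and the conformal structure. The pair $(F,S)$ is a critical point. Let $q(\xi,\mu)$ be the Hessian there. Area equals energy for the induced conformal structure. So $Q(s)=q(s,\mu)$, where $\mu$ is the variation of that structure along $s$.

By Lemma \ref{coordinates}, $\mu=\mu_\ld+\bar\partial W$. The pair $(\dd F(W),\bar\partial W)$ lies in the kernel of $q$, by diffeomorphism invariance. Hence $Q(s)=q(\xi,\mu_\ld)$, where $\xi=s-\dd F(W)$ is odd and $|\xi|\geq|s|$.

As a function of $\xi$, the quantity $q(\xi,\mu_\ld)$ is the sum of $\|\dd\xi\|_{L^2}^2$, a linear term bounded by $C\|\mu_\ld\|_{L^2}\|\dd\xi\|_{L^2}$, and a constant. It is minimized by the variation $\xi_\ld$ of the harmonic map, and its minimum is $\Hess\CE(\ld,\ld)$. In particular, $\|\dd\xi_\ld\|_{L^2}\leq C\|\mu_\ld\|_{L^2}\leq C|\ld|$. By Proposition \ref{critical},
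\begin{align*}
Q(s)=\Hess\CE(\ld,\ld)+\|\dd(\xi-\xi_\ld)\|^2_{L^2}\geq c\,\|\dd\xi\|^2_{L^2}~.
\end{align*}

Since $\xi$ is odd, it has mean zero on each $S_v$, and on each small circle around a fixed point. The Poincar\'e inequalities on these pieces and circles give $\int r^{-2}|\xi|^2\leq C\int|\dd\xi|^2$. Thus $\int r^{-2}|s|^2\leq C\,Q(s)$. As $\CA$ is bounded, also $\int|\nabla s|^2=Q(s)+\int\langle\CA s,s\rangle\leq C\,Q(s)$.
\end{proof}

\section{Minimal surfaces in the K3 surface}

Identify $(\BR^4,G)$ with Euclidean space by means of $G^{1/2}$. In the sphere of complex structures, fix a point $I$ orthogonal to $J_0$. The tangent plane $\Pi$ of $F$ at a fixed point of $\iota$ is $O(\vep)$-close to that of some $f_v$. So $\Pi$ lies in a compact set of oriented planes whose complex structures $a(\Pi)$ are different from $\pm I$.

\subsection{Discs in the Eguchi--Hanson space}

Let $M_0$ be the Eguchi--Hanson resolution of $(\BR^4,I)/\{\pm1\}$, and let $Z$ be its exceptional curve. Write $r$ for the Euclidean radius, and put $\varrho=(1+r^4)^{1/4}$.

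The plane $\Pi$ is rotated by a circle subgroup of the tri-holomorphic $\mathrm{SU}(2)$. In $I$-holomorphic coordinates that diagonalize this subgroup, its moment map is, after normalization,
\begin{align*}
\mathbf m=\Big(\sqrt{1+r^{-4}}\,\big(|z_1|^2-|z_2|^2\big),\ 2z_1z_2\Big)\in\BR\oplus\BC~.
\end{align*}
This map presents $M_0$ as a Gibbons--Hawking space with centers $c_\pm=(\pm1,0)$ and potential $V=\sum_\pm(2|\mathbf m-c_\pm|)^{-1}$. Directions in $\BR\oplus\BC$ correspond to complex structures, with the first axis corresponding to $\pm I$. The preimage of a straight line is holomorphic for the complex structure of its direction; see \cite[\S4]{LO}.

For the flat moment map, $\Pi/\{\pm1\}$ is the preimage of the ray in the direction $a(\Pi)$. Define
\begin{align*}
D_\pm(\Pi)=\mathbf m^{-1}\big(c_\pm+\BR_{\geq0}\,a(\Pi)\big)~.
\end{align*}
These are smooth, properly embedded, holomorphic discs, and they depend smoothly on $\Pi$. At infinity, each is a normal graph over $\Pi/\{\pm1\}$ whose $k$-th derivatives are $O(r^{-1-k})$.

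The curve $Z$ is the preimage of the segment $[c_-,c_+]$. It meets each disc once and transversally. The segment leaves one center and enters the other, so
\begin{align}
D_+(\Pi)\cdot Z=-D_-(\Pi)\cdot Z=\pm1~. \label{signs}
\end{align}

\begin{lem}\label{disc}
There is $c>0$ such that $Q(s)\geq c\int|\nabla s|^2+\varrho^{-2}|s|^2$ for every compactly supported normal field $s$ on $D_\pm(\Pi)$.
\end{lem}

\begin{proof}
The induced metric is a multiple of $V\dd x^2+V^{-1}\dd\theta^2$, where $x$ is the distance along the ray and $V=x^{-1}+O(x^{-2})$ for large $x$. The coordinate $u=\exp(\int V\dd x+i\theta)$ identifies the disc with $\BC$. In it, $1+|u|$ is comparable to $\varrho^2$, and the metric is comparable to $\varrho^{-2}|\dd u|^2$.

Use $\nu\cong T^*D_\pm$ to write $s=h\,\dd u$, and let $\psi=\frac12\log(1+|u|^2)$. Integration by parts gives the Carleman--H\"ormander inequality
\begin{align*}
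\int_\BC|h_{\bar u}|^2e^\psi\geq\int_\BC\psi_{u\bar u}|h|^2e^\psi=\frac12\int_\BC(1+|u|^2)^{-3/2}|h|^2~.
\end{align*}
In intrinsic terms, $Q(s)=2\int|\nabla''s|^2\geq c\int\varrho^{-6}|s|^2$.

The ambient curvature is $O(\varrho^{-6})$ and the second fundamental form is $O(\varrho^{-3})$. So $\CR-\CA=O(\varrho^{-6})$, and $Q(s)$ controls $\int|\nabla s|^2$ as well. Finally, the holonomy of $\nu$ around the circle $|u|=R$ tends to $-1$ as $R\to\infty$. On large circles, the integral of $|\nabla s|^2$ therefore controls that of $\varrho^{-2}|s|^2$.
\end{proof}

\subsection{The Kummer metrics}

Let $X$ be the minimal resolution of $(T^4,I)/\{\pm1\}$. For small $\dt>0$, let $\tilde g_\dt$ be the usual patched K\"ahler metric. It is the Eguchi--Hanson metric of length scale $\dt$ near each exceptional curve, and is equal to $G$ away from these curves. The potentials are interpolated on fixed annuli.

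Let $g_\dt$ be the Ricci-flat metric in the same K\"ahler class, and write the difference of the K\"ahler forms as $i\partial\bar\partial\phi$ with $\int\phi=0$. Kobayashi \cite[(46)--(48)]{Ko} proved that
\begin{align*}
\|\phi\|_{C^k(X,\tilde g_\dt)}\leq C_k\,\dt^{4-k}~;
\end{align*}
see \cite{Ly} for a detailed proof.

Let $\varrho$ now be a smooth positive function on $X$ that equals $(\dt^4+r^4)^{1/4}$ in fixed neighborhoods of the exceptional curves, and is comparable to $1$ elsewhere. Rescale a ball of radius comparable to $\varrho$ to unit size. The rescaled potential is $O(\dt^2)$ in $C^2$ and bounded in $C^3$. The ratio of the two volume forms is $1+O(\dt^4)$ with all derivatives. Schauder estimates for the Monge--Amp\`ere equation then show that $g=g_\dt$ satisfies
\begin{align}
|\nabla^k(g-\tilde g_\dt)|\leq C\,\dt^2\varrho^{-k}\qquad\text{for }0\leq k\leq10~. \label{metric}
\end{align}
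After doubling $C$, this holds for all metrics $g$ in some neighborhood of $g_\dt$.

\subsection{Gluing}

Let $\Gm$ be an $L$-bounded diagram. Near a fixed point of $\iota$, the immersion $F$ is the graph over its tangent plane $\Pi$ of an odd function, which is $O(r^3)$. Choose either of the discs $D_\pm(\Pi)$ and scale it by $\dt$. For $r\gg\dt$, it is the graph of a function which is $O(\dt^2r^{-1})$.

Use the disc for $r\leq\dt^{1/2}$, use $F$ for $r\geq2\dt^{1/2}$, and interpolate between the two graphs with a cut-off function. Doing this at every fixed point produces an immersed surface $\Sm_\dt$ in $X$, diffeomorphic to $S/\iota$.

\begin{prop}\label{gluing}
Given $L$ and $\vep$ as above, the following holds for all sufficiently small $\dt$ and all hyper-K\"ahler metrics $g$ in a neighborhood of $g_\dt$. For every $L$-bounded diagram $\Gm$ and every choice of discs, there is a normal graph over $\Sm_\dt$ of size $O(\dt^{3/2})$ which is a strictly stable minimal surface. Its type is that of $\Gm$.
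\end{prop}

\begin{proof}
The first three steps use only \eqref{metric}, and their constants are independent of $\dt$ and $\Gm$. Define $\CJ$ and $Q$ on $\Sm_\dt$ by the same formulas as before.

The conformal metric $\hat g=\varrho^{-2}g|_{\Sm_\dt}$ has uniformly bounded geometry. In this metric, $\Sm_\dt$ has one block for each vertex, consisting of a bounded core and at most four capped cylinders. Since $\Gm$ is $L$-bounded, a ball of radius $R\geq1$ meets at most $CR$ blocks, and so has area at most $CR^2$. Fix $\alpha\in(0,1)$. Let $\|\cdot\|_{k,\alpha}$ be the H\"older norms defined by $\hat g$ on the base and by $g$ on the normal bundle.

\emph{Step 1: coercivity.} We claim that
\begin{align}
Q(s)\geq c\int_{\Sm_\dt}|\nabla s|^2+\varrho^{-2}|s|^2~. \label{coercive}
\end{align}
Choose $\chi_1^2+\chi_2^2=1$, with $\chi_1$ supported in $r\leq\dt^{1/4}$, with $\chi_2$ supported in $r\geq\dt^{3/4}$, and with $|\dd\chi_j|\leq C(\varrho\,|\log\dt|)^{-1}$. Then
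\begin{align*}
Q(s)=Q(\chi_1s)+Q(\chi_2s)-\int\big(|\dd\chi_1|^2+|\dd\chi_2|^2\big)|s|^2~.
\end{align*}
On the support of $\chi_1$, the surface and the metric differ from the scaled discs and the Eguchi--Hanson metric by $O(\dt^{1/2})$ in scale-invariant norms. On the support of $\chi_2$, they differ from $F$ and $G$ by the same amount. Lemma \ref{disc} and Proposition \ref{flatstable} therefore give \eqref{coercive} for $\chi_1s$ and for $\chi_2s$. The cut-off terms are absorbed when $\dt$ is small.

\emph{Step 2: the linear estimate.} By \eqref{coercive}, $\CJ$ is invertible. Suppose that $\varrho^2\CJ s=f$. Fix a point $x$ and let $\chi=\exp(-\kappa\,\mathrm{dist}_{\hat g}(x,\cdot))$, where $\kappa^2=c/2$. With integrals taken in $\hat g$,
\begin{align*}
c\int\chi^2|s|^2\leq Q(\chi s)=\int\chi^2\langle f,s\rangle+\int|\dd\chi|^2_{\hat g}\,|s|^2\leq\int\chi^2\langle f,s\rangle+\frac c2\int\chi^2|s|^2~.
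\end{align*}
By the area bound, $\|\chi s\|_{L^2(\hat g)}\leq C\sup|f|$. Interior estimates near each $x$ now give
\begin{align}
\|s\|_{2,\alpha}\leq C\,\|\varrho^2\CJ s\|_{0,\alpha}~. \label{inverse}
\end{align}

\emph{Step 3: the nonlinear problem.} Let $H(s)$ be the mean curvature vector of the normal graph of $s$, transported back along the normal geodesics and projected to the normal bundle of $\Sm_\dt$. When $s/\varrho$ is small in $C^1$, the graph is immersed, and it is minimal exactly when $H(s)=0$.

In the interpolation region, both graph functions are $O(\dt^{3/2})$ together with their $\hat g$-derivatives. Elsewhere, $\Sm_\dt$ is minimal for a metric which differs from $g$ by $O(\dt^2)$ in the sense of \eqref{metric}. Here we use that $\tilde g_\dt-G=O(\dt^4r^{-4})$. Hence
\begin{align*}
\|\varrho^2H(0)\|_{0,\alpha}\leq C\dt^{3/2}~.
\end{align*}
Write $\varrho^2H(s)=\varrho^2H(0)-\varrho^2\CJ s+\mathcal N(s)$. After rescaling, $\varrho H(s)$ is a function of the $2$-jet of $s/\varrho$ with uniformly bounded derivatives. As $\varrho\geq\dt$,
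\begin{align*}
\|\mathcal N(s)-\mathcal N(s')\|_{0,\alpha}\leq C\dt^{-1}\big(\|s\|_{2,\alpha}+\|s'\|_{2,\alpha}\big)\|s-s'\|_{2,\alpha}
\end{align*}
whenever $\|s\|_{2,\alpha},\|s'\|_{2,\alpha}\leq c\dt$. By \eqref{inverse} and the contraction principle, $H(s)=0$ has a solution with $\|s\|_{2,\alpha}\leq C\dt^{3/2}$. It is smooth by elliptic regularity. Its graph is $O(\dt^{1/2})$-close to $\Sm_\dt$ in the scale-invariant $C^2$-norm. Thus \eqref{coercive} persists with a smaller constant, and the graph is strictly stable.

\emph{Step 4: the type.} The genus is $b_1(\Gm)$. The K\"ahler form and the normalized holomorphic volume form of $g_\dt$ are uniformly close to those of the flat and Eguchi--Hanson models in the respective regions. For $g=g_\dt$, the Gauss map is therefore close to the constant $a(\Pi)$ on each disc, and to the Gauss map of $F$ elsewhere. Lemma \ref{shape} gives its degree. For nearby $g$, the normal bundle is isomorphic to that of $\Sm_\dt$, so the degree is the same by \eqref{normal}.
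\end{proof}

\subsection{Proofs of the theorems}

It remains to write down enough diagrams. We use one building block and one operation.

\emph{The ladder with $m\geq1$ rungs.} Take a path $v_0,\ldots,v_{2m}$ colored $1,0,1,\ldots,0,1$, and a path $v_0',\ldots,v_{2m}'$ colored $2,3,2,\ldots,3,2$. Give $v_j$ and $v_j'$ the label $\frac12\lfloor j/2\rfloor\in E_2$. For each odd $j$, join $v_j$ to $v_j'$ by a path through two new vertices, colored $1$ and $2$ in this order, and both labeled $\ell(v_j)+\eta$.

Condition (a) of Definition \ref{diagram} is immediate. The negative clusters are the $m$ middle edges of the rungs. There are two positive clusters, and each is a tree with the coprime color counts $m$ and $2m+1$. So the ladder is a diagram of type $(m-1,m)$.

\emph{Joining.} Suppose that two diagrams have vertices $v$ and $v'$ of valence one, both on positive edges, whose colors are $\{1,2\}$ or $\{3,0\}$. Add the negative edge $vv'$. It forms a new cluster by itself, and the other clusters do not change. In the second diagram, we may translate all the labels of even-colored vertices by one element of $E_2$, and all those of odd-colored vertices by another. These two translations can be chosen so that (a) holds at $v$ and $v'$. The result is again a diagram.

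\begin{proof}[Proof of Theorem B]
The diagrams below are $L$-bounded for some $L$ depending only on $N$. We apply Proposition \ref{gluing} with this $L$, choosing first $\vep$ and then $\dt$.

(1) Put $j=\lfloor\gm/N\rfloor+1$. Take $j$ ladders with $m_1,\ldots,m_j\leq N+1$ rungs, where $\sum(m_i-1)=\gm$, and join them in a row. The result has first Betti number $\gm$, and its number of negative edges is
\begin{align*}
\sum m_i+(j-1)=\gm+1+2\lfloor\gm/N\rfloor~.
\end{align*}
Now lengthen the row by joining diagrams that consist of a single positive edge. Each of them raises $d$ by one and leaves $\gm$ unchanged.

(2) Take the path with $8m$ vertices whose colors repeat $0,1,2,3$ and whose labels repeat $0,0,\eta,\eta$. It is a diagram of type $(0,4m-1)$. Tori of colors $k$ and $k+2$ have opposite homology classes. Thus $[\Sm_\dt]$ maps to zero in $H_2(T^4/\{\pm1\};\BQ)$, and is a rational combination of the exceptional curves.

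Each of the four maps $f_v$ occurs $2m$ times, and each neck removes two half-periods with the same image. So an even number of fixed points of $\iota$ lie over each point of $E_2\times E_2$. By \eqref{signs}, the discs can be chosen so that $\Sm_\dt$ has intersection number zero with every exceptional curve. Then $[\Sm_\dt]=0$ in the torsion-free group $H_2(X;\BZ)=\pi_2(X)$. The spheres obtained for different $m$ have different degrees.

(3) Take adjacent vertices of colors $0$ and $3$. Attach $p\leq3$ leaves of color $3$ to the first, and $q\leq3$ leaves of color $0$ to the second. Give vertices of the same color distinct labels. All edges are negative, and (b) holds provided that $pq\neq1$. This gives diagrams of type $(0,d)$ for all $d=p+q+1\in\{1,\ldots,7\}$.

Tori of the same color are disjoint. Two tori of different colors meet at a single point of $E_2\times E_2$, through which no third torus passes. If their vertices are adjacent, this point is replaced by an embedded neck, by the proof of Lemma \ref{shape}.

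If they are not adjacent, use $D_+$ on one sheet and $D_-$ on the other. For $\vep=0$, the two tangent planes are rotated by the same circle subgroup. The corresponding rays $c_++\BR_{\geq0}J_0$ and $c_--\BR_{\geq0}J_0$ are disjoint. The discs are then disjoint, and are asymptotic to transverse planes. For small $\vep$ and $\dt$, the two sheets of $\Sm_\dt$ therefore stay at distance at least $c\varrho$ from each other. The perturbation in Proposition \ref{gluing} has size $O(\dt^{1/2}\varrho)$, so the minimal sphere is embedded. Its self-intersection is $\deg\nu=-2-2d$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Proposition \ref{obstruction} gives the necessary conditions when $d>0$. Theorem B with $N>\gm$ realizes every type with $d\geq\gm+1$ by a strictly stable surface.

Surfaces with $d=0$ are holomorphic curves, and K3 surfaces contain smooth curves of every genus. They are stable, and the kernel of $Q$ is the space of holomorphic $1$-forms. Hence they are strictly stable exactly when $\gm=0$.

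Finally, embed a curve of genus $2$ in its Jacobian, with a flat K\"ahler metric. It minimizes area and has self-intersection $2$. The flat metric is also hyper-K\"ahler for the opposite orientation. For that orientation $\deg\nu=-2$, so the type is $(2,2)$.
\end{proof}

We close with a few comments.
\begin{enumerate}
\item Theorem A needs the surface to be immersed. The Atiyah--Hitchin sphere is calibrated \cite{TW}, so its branched double covers minimize area. They have $d=2$ and arbitrary genus.

\item Tsai and Wang call a minimal surface \emph{strongly} stable if $\CR-\CA$ is pointwise positive definite. By \eqref{trace}, such a surface has $K>0$ and is a sphere. Our examples of positive genus are thus strictly stable but not strongly stable.

\item We do not know whether the exceptional type $(2,2)$ occurs in a K3 surface. By the proof of Proposition \ref{obstruction}, the bundle $T^*\Sm\otimes A^{-1}$ of such a surface would have a non-zero parallel section. We also do not know the full list of types realized by embedded surfaces, or by area minimizers.
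\end{enumerate}

\end{document}
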